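\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{pr}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\begin{document}

\title[Parabolic transmission problems at a junction]{Failure of null controllability and of H\"older propagation of smallness at a junction of interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq3$ we construct a uniformly parabolic equation in divergence form whose time independent leading coefficient is $C^\infty$ up to the boundary in each of three regions meeting along a smooth edge, and which is not null controllable, in any time, from any set at positive distance from the edge. The H\"older propagation of smallness, which holds across each single interface, fails at the edge. The regularity in the example cannot be raised to analyticity: we prove null controllability for all piecewise analytic coefficients on polyhedral partitions, whatever their anisotropy.
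\end{abstract}

\maketitle

\section{Introduction}\label{intro}

This paper deals with the controllability and the quantitative unique continuation properties of the equation
\begin{equation}\label{heat}
\partial_ty-\dive(A\nabla y)=0\ \mbox{ in }\Omega\times(0,T),\qquad y=0\ \mbox{ on }\partial\Omega\times(0,T),
\end{equation}
when the symmetric, uniformly elliptic, time independent matrix $A$ jumps across several interfaces that meet each other. We first recall the two properties in question and what is known about them.

The equation is \emph{null controllable} in time $T$ from an open set $\omega\subset\Omega$ if every initial state in $L^2(\Omega)$ can be driven to zero at time $T$ by a source in $L^2(\omega\times(0,T))$. By duality, this holds if and only if the solutions of \eqref{heat} satisfy
\begin{equation}\label{obs}
\|y(T)\|_{L^2(\Omega)}\leq C\|y\|_{L^2(\omega\times(0,T))}.
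\end{equation}
A \emph{H\"older propagation of smallness} from $\omega$ to an open set $O$ is an estimate
\begin{equation}\label{holder}
\|y\|_{L^2(O\times(t_1,t_2))}\leq C\|y\|^{\vartheta}_{L^2(\omega\times(0,T))}\|y\|^{1-\vartheta}_{L^2(\Omega\times(0,T))},
\end{equation}
with $0<t_1<t_2<T$ and $\vartheta\in(0,1)$.

For regular coefficients \eqref{obs} is due to Lebeau and Robbiano \cite{LR} and to Fursikov and Imanuvilov \cite{FI}. If $n=1$, bounded measurable coefficients are enough \cite{AE}. If $n\geq3$, even unique continuation can fail for H\"older continuous coefficients \cite{Pl,Mi,Fi}. Composite materials lead to an intermediate class, that of coefficients which are regular away from finitely many hypersurfaces.

The case of one smooth interface is well understood. For scalar coefficients, null controllability was proved in \cite{DOP} under a monotonicity condition, which was removed by Le Rousseau and Robbiano \cite{LRR1,LRR2}. Elliptic Carleman estimates for general anisotropic jumps were obtained in \cite{LRL} for smooth coefficients and in \cite{DFLVW} for Lipschitz ones, and they yield H\"older propagation of smallness \cite{FLVW,CW}. Francini and Vessella \cite{FV} proved the parabolic Carleman estimate, and a local form of \eqref{holder} across the interface, for general anisotropic Lipschitz coefficients. Some special configurations in which the interface reaches the boundary are treated in \cite{BDL,BDT}.

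These results do not apply at a \emph{junction}, where three or more regions meet. Unique continuation is not affected by a junction, since one can go around it. The constants obtained in this way, however, degenerate as the junction is approached. It is therefore natural to ask whether \eqref{obs} and \eqref{holder} hold for all piecewise smooth matrices.

\bigskip

We show that the answer is negative in every dimension $n\geq3$, already for a triple junction and for two flat interfaces crossing each other (Theorem \ref{main} and Corollary \ref{cor}). The control is allowed to act in all the regions, on the complement of an arbitrarily thin tube around the junction. To our knowledge this is the first counterexample to null controllability for a uniformly parabolic equation \eqref{heat} with piecewise smooth coefficients on a finite partition. We also show that the answer is positive for piecewise analytic matrices on polyhedral partitions (Theorem \ref{analytic}). The matrix in the counterexample is an arbitrarily small $C^\infty$ perturbation of such a matrix.

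The mechanism is the following. An anisotropic interface can increase the exponential rate at which a solution decays, provided that the solution oscillates in a suitable tangential direction. This is the phenomenon behind the necessary condition on Carleman weights found in \cite{LRL}. We design a medium in which the direction of decay spirals around an edge. At each turn, a solution that oscillates along the edge gains a fixed factor in the rate at one interface. Solutions that are constant along the edge then carry the gain across the other interfaces. A mode of energy $\lambda$ trapped near the edge has room for a number of turns proportional to $\log\lambda$, so its rate of decay grows by a power of $\lambda$.

The idea of passing from one solution to another by a small change of the coefficients goes back to Pli\'s \cite{Pl} and Miller \cite{Mi}; see also \cite{Me,Fi}. The idea of building a counterexample from the failure of the conditions for a Carleman estimate is that of Alinhac \cite{Al}. We replace the explicit transitions used in these constructions by a general gluing result (Proposition \ref{glue}), which produces a real symmetric perturbation supported away from the interfaces. The positive result combines the method of \cite{LR} with a complex dilation argument in the spirit of \cite{AN,AC}.

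The theorems are stated in Section \ref{notstat}. The counterexample is constructed in Sections \ref{step1}--\ref{step3}, and analytic coefficients are treated in Section \ref{secan}. The Appendix contains an inequality for Bessel functions.

\section{Notations and statement of the main theorems}\label{notstat}

\subsection{General notations}
We write $\TT=\RR/2\pi\mathbb Z$ and $X=(x,z)\in\RR^2\times\TT^{n-2}$. The open ball of radius $\rho$ centered at $p$ is $B_\rho(p)$. Solutions are weak solutions. The letters $c$ and $C$ stand for positive constants, which may change from one occurrence to the next.

We use Harnack's inequality in the following form. If $G$ is uniformly elliptic, $|V|\leq\mu^2$, $\mu\rho\geq1$, and $w>0$ solves $\dive(G\nabla w)=Vw$ in $B_{3\rho}(p)$, then
\begin{equation}\label{harnack}
|\log w(x)-\log w(x')|\leq C(1+\mu|x-x'|),\qquad x,x'\in B_{2\rho}(p).
\end{equation}

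Let $D\subset B_1(0)\subset\RR^2$ be any convex polygon containing the origin in its interior, with consecutive vertices $Q_0,Q_1,\dots,Q_M=Q_0$, where $M\geq3$. Let $\Gamma_i$ be the open sector between the rays through $Q_{i-1}$ and $Q_i$. We set
\[
\Omega=D\times\TT^{n-2},\qquad\Omega_i=(D\cap\Gamma_i)\times\TT^{n-2},\qquad\mathcal E=\{0\}\times\TT^{n-2}.
\]
The set $\Sigma$ is the union of the $M$ closed rays, multiplied by $\TT^{n-2}$. It consists of $M$ flat interfaces meeting along the edge $\mathcal E$. For $M=3$ we have a triple junction, and for a centered square we have two interfaces crossing at a right angle.

\subsection{Main results}

\begin{theo}\label{main}
Let $n\geq3$ and $\beta>1$. There is a symmetric, uniformly elliptic matrix $A_0$ on $\Omega$, which is a polynomial in $x$ on each $\Omega_i$, with the following property. Every neighborhood of $0$ in $C^\infty(\overline\Omega)$ contains a symmetric matrix $H$, vanishing to infinite order on $\Sigma$, such that $A=A_0+H$ is uniformly elliptic and there are $\lambda_k\to\infty$, $\delta_k\to0$ and $u_k\in H^1_0(\Omega)$ with
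\[
\|u_k\|_{L^2(\Omega)}=1,\qquad\supp u_k\subset\{|x|\leq\delta_k\},
\]
for which the solutions $y_k$ of \eqref{heat} with $y_k(0)=u_k$ satisfy
\begin{equation}\label{quasi}
\sup_{t\geq0}\|y_k(t)-e^{-\lambda_kt}u_k\|_{L^2(\Omega)}\leq e^{-\lambda_k^\beta}.
\end{equation}
\end{theo}

\begin{cor}\label{cor}
Let $A$ be as in Theorem \ref{main}, let $T>0$, and let $\omega\subset\Omega$ be an open set at positive distance from $\mathcal E$. Then \eqref{heat} is not null controllable from $\omega$ in time $T$. Moreover, if $O$ is a neighborhood of $\mathcal E$, then \eqref{holder} fails for every choice of $C$, $\vartheta$, $t_1$, $t_2$.
\end{cor}

\begin{proof}
For large $k$, the function $u_k$ vanishes in $\omega$ and is supported in $O$. By \eqref{quasi}, for $0\leq t\leq T$,
\[
\|y_k(t)\|_{L^2(\omega)}\leq e^{-\lambda_k^\beta},\qquad\|y_k(t)\|_{L^2(O)}\geq\tfrac12e^{-\lambda_kT},\qquad\|y_k(t)\|_{L^2(\Omega)}\leq1.
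\]
Since $\beta>1$, this contradicts both \eqref{obs} and \eqref{holder}.
\end{proof}

\begin{rem}\rm
The example can be placed in any bounded domain of $\RR^n$. The map $(x_1,z_1)\mapsto\sqrt{2(x_1+2)}\,(\cos z_1,\sin z_1)$ preserves area. Using such a map once for each circle, we obtain a smooth volume preserving embedding of $\overline\Omega$ in $\RR^n$, which preserves the form of \eqref{heat}. The proof of \eqref{quasi} uses only the values of $A$ on the supports of the $u_k$. Hence, after a dilation and a translation, $A$ can be extended outside a tube around the edge in any uniformly elliptic way. For $n=M=3$ the interfaces in the tube are three smooth surfaces meeting along a circle.
\end{rem}

\begin{theo}\label{analytic}
Let $n\geq2$ and let $\Omega$ be a bounded Lipschitz domain of $\RR^n$, or of $\RR^2\times\TT^{n-2}$, whose closure is triangulated by finitely many flat simplices. Let $A$ be symmetric and uniformly elliptic, and suppose that its restriction to each open $n$-simplex extends analytically to a neighborhood of the closure. For every nonempty open set $\omega\subset\Omega$ there is $C$ such that
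\begin{equation}\label{spectral}
\|f\|_{L^2(\Omega)}\leq\exp\big(C\sqrt\lambda\,(\log\lambda)^C\big)\|f\|_{L^2(\omega)}
\end{equation}
whenever $\lambda\geq3$ and $f$ is a linear combination of Dirichlet eigenfunctions of $-\dive(A\nabla\,\cdot\,)$ with eigenvalues at most $\lambda$. In particular, \eqref{heat} is null controllable from $\omega$ in every time $T>0$.
\end{theo}

Theorem \ref{analytic} applies to $A_0$. Thus null controllability is destroyed by a perturbation which changes no Taylor coefficient at any point of the interfaces.

The proof of Theorem \ref{main} has three steps. In Step 1 we define $A_0$ and a weight, and we find near every point a solution which, relative to the weight, has a sharp peak there. In Step 2 we show that such local solutions can be glued. In Step 3 we apply this to a mode trapped near the edge. Throughout these steps $n=3$. For $n>3$ it suffices to complete $A_0$ by an identity block and to take functions independent of the additional variables.

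\section{Step 1: the reference medium and its local solutions}\label{step1}

\subsection{Unfolding the junction}\label{unfold}
For a small $\eps>0$, to be fixed in Lemma \ref{weight}, let
\[
P_0=(1,\tfrac12+\eps),\qquad P_M=(1,\tfrac12-\eps).
\]
Divide the segment $P_0P_M$ by consecutive points $P_1,\dots,P_{M-1}$ so that the lengths $|P_i-P_{i-1}|$ are proportional to the areas of the triangles $0\,Q_{i-1}Q_i$. Let $T_i$ be the linear map that sends $P_{i-1},P_i$ to $Q_{i-1},Q_i$. Then $|\det T_i|$ does not depend on $i$.

Together, the $T_i$ form a piecewise linear homeomorphism $\xi\mapsto x$ from the wedge
\[
\mathcal W=\{\xi\in\RR^2:|\xi_2-\xi_1/2|<\eps\xi_1\}
\]
onto $\RR^2\setminus\Sigma_0$, where $\Sigma_0$ is the closed ray through $Q_0$. We call $\Sigma_0$ the \emph{cut}. Both sides of $\mathcal W$ are mapped onto the cut, and two points on them have the same image when they have the same $\xi_1$. Hence $r(x)=\xi_1$ is a continuous function of $x$, comparable to $|x|$.

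We define $A_0=\diag(G(x),b(x))$ by
\begin{equation}\label{A0}
G=T_iT_i^{\top}\ \mbox{ in }\Gamma_i,\qquad
b=\begin{cases}b_1&\mbox{in }\Gamma_1,\\1+|x|^2&\mbox{in }\Gamma_2,\dots,\Gamma_{M-1},\\2&\mbox{in }\Gamma_M,\end{cases}
\end{equation}
where the constant $b_1\geq2$ will be fixed in Lemma \ref{oncut}. Given $\lambda>0$, we write
\[
L=\dive(A_0\nabla\,\cdot\,)+\lambda .
\]

Since all the $T_i$ have the same Jacobian, the form $\int(G\nabla w\cdot\nabla w+Vw^2)\,dx$ is a constant multiple of $\int(|\nabla_\xi w|^2+Vw^2)\,d\xi$. Therefore, away from the cut, the equation
\begin{equation}\label{planar}
\dive(G\nabla w)=Vw,
\end{equation}
including its transmission conditions, is simply $\Delta_\xi w=Vw$.

Near $Q_0$ we use the following chart. We keep the coordinate $\xi$ on $\Gamma_M$. On $\Gamma_1$ we compose it with the orientation preserving linear similarity that takes $P_0$ to $P_M$, whose ratio is $\varsigma=|P_M|/|P_0|<1$. This gives a bi-Lipschitz chart, still denoted by $\xi$, in which $Q_0$ corresponds to $P_M$. The Dirichlet integral is invariant under similarities of the plane, so \eqref{planar} becomes
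\begin{equation}\label{planarcut}
\Delta_\xi w=\widetilde Vw,\qquad\widetilde V=V\mbox{ in }\Gamma_M,\quad\widetilde V=\varsigma^{-2}V\mbox{ in }\Gamma_1,
\end{equation}
in the sense of distributions in a full neighborhood of $P_M$.

\subsection{The weight}
Let $\gamma=40\beta$ and, for $\kappa>0$, set
\begin{equation}\label{phi}
\phi=\xi_1^\gamma-\kappa\,\xi_1^{\gamma-2}(\xi_2-\xi_1/2)^2\qquad\mbox{in }\mathcal W.
\end{equation}
On both sides of $\mathcal W$ this equals $(1-\kappa\eps^2)\xi_1^\gamma$. Hence $\phi$ defines a locally Lipschitz function of $x\in\RR^2$, homogeneous of degree $\gamma$.

\begin{lemma}\label{weight}
We can fix $\kappa$ and $\eps$ so that $\phi$ is comparable to $r^\gamma$, and the following holds at every point of the segment $P_0P_M$, with derivatives taken in $\xi$. The vector $g=\nabla\phi$ is nonzero and, if $\nu=g/|g|$ and $e$ is a unit vector orthogonal to $\nu$, then
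\begin{itemize}
\item[(a)] $D^2\phi+2\gamma^2(e\otimes e-\nu\otimes\nu)$ is negative definite;
\item[(b)] $D^2\phi\,\nu\cdot\nu<0$;
\item[(c)] at $P_M$, the vector $\nu$ is transversal to $\partial\mathcal W$ and points out of $\mathcal W$.
\end{itemize}
\end{lemma}

\begin{proof}
At the point $(1,\frac12)$ we have $\phi=1$, $g=(\gamma,0)$ and
\[
D^2\phi\,v\cdot v=\gamma(\gamma-1)v_1^2-2\kappa(v_2-v_1/2)^2 .
\]
On the line $v_2=v_1/2$ the form in (a) equals $(\gamma(\gamma-1)-\frac32\gamma^2)v_1^2$, which is negative for $v\neq0$. Thus (a) and (b) hold at this point if $\kappa$ is large. The vector $(1,0)$ crosses the ray through $(1,\frac12)$ transversally, in the direction of decreasing $\xi_2/\xi_1$. With $\kappa$ fixed, all the statements follow by continuity for small $\eps$.
\end{proof}

\subsection{Local solutions}
Given $p\neq0$ and $N>0$, we look for solutions near $p$ such that, with $r=r(p)$,
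\begin{equation}\label{peak}
|w(x)|\leq\exp\Big(-N\,\frac{\phi(x)-\phi(p)}{r^\gamma}-cN\,\frac{|x-p|^2}{r^2}\Big).
\end{equation}
Away from the cut we use solutions independent of $z$, which do not see the coefficient $b$.

\begin{lemma}\label{offcut}
There is $c>0$ with the following property. Let $\lambda,N>0$, let $p\in\bigcup_i\Gamma_i$, and let $d=c\dist(p,\Sigma_0)$. Then there is a solution $w=w(x)$ of $Lw=0$ in $B_d(p)\times\TT$ which satisfies \eqref{peak} and $|\nabla w(p)|\geq cN/r$.
\end{lemma}

\begin{proof}
After the dilation $x\mapsto x/r$ and the passage to the coordinate $\xi$, the point $p$ lies on the segment $P_0P_M$. The equation becomes $\Delta w+k^2w=0$ with $k=r\sqrt\lambda$. Take $g,\nu,e$ at $p$ as in Lemma \ref{weight}, and put
\[
\rho_0=\frac{|g|}{2\gamma^2},\qquad q=p+\rho_0\nu,\qquad\Psi=|g|\rho_0\log\frac{|\xi-q|}{\rho_0}.
\]
At $p$ we have $\Psi=0$, $\nabla\Psi=-g$ and $D^2\Psi=2\gamma^2(e\otimes e-\nu\otimes\nu)$. By (a),
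\[
\Psi\leq\phi(p)-\phi-c|\xi-p|^2
\]
in a neighborhood of $p$. By compactness, $c$ and the size of the neighborhood do not depend on $p$.

Let $(\rho,\theta)$ be polar coordinates centered at $q$, with $\theta=0$ at $p$. By Lemma \ref{bessel}, with $Y=N|g|\rho_0$, there is $\alpha>0$ such that
\[
|J_\alpha(k\rho)|\leq J_\alpha(k\rho_0)\,e^{N\Psi},\qquad J_\alpha(k\rho_0)>0 .
\]
The function $w=J_\alpha(k\rho)\cos(\alpha\theta)/J_\alpha(k\rho_0)$ solves the equation near $p$. It satisfies $|w|\leq e^{N\Psi}$ and $w(p)=1$. This gives \eqref{peak}, and also $\nabla_\xi w(p)=-Ng$.
\end{proof}

On the cut, the slope of $\phi$ jumps upwards. Here we use solutions that oscillate in $z$, and the jump of $b$.

\begin{lemma}\label{oncut}
There are constants $b_1\geq2$, $c$ and $C$ with the following property. Let $p\in\Sigma_0$ with $0<r=r(p)\leq1$, let $N\geq C$, and suppose that $r\sqrt\lambda\leq N^{7/6}$. Then there are an integer $j$, with $1\leq j\leq CN^{7/6}/r$, and a positive solution of
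\[
\dive(G\nabla w)=(j^2b-\lambda)w\qquad\mbox{in }B_{cr}(p)
\]
which satisfies \eqref{peak} and
\begin{equation}\label{lowcut}
w\geq\exp(-CN^{5/6})\qquad\mbox{in }B_{crN^{-1/3}}(p).
\end{equation}
\end{lemma}

\begin{proof}
After the dilation $x\mapsto x/r$ we work near $P_M$, in the chart of Section \ref{unfold}. Let $\zeta$ be the signed distance from the cut in this chart, positive on the side of $\Gamma_1$. By \eqref{planarcut} the equation is $\Delta w=V_\pm w$ for $\pm\zeta>0$, where
\[
V_-=r^2(2j^2-\lambda),\qquad V_+=\varsigma^{-2}r^2(b_1j^2-\lambda).
\]
Take $g,\nu,e$ at $P_M$ as in Lemma \ref{weight}, and write $\xi=P_M+t\nu+se$. Let $j$ be the least positive integer for which $V_-\geq N^2|g|^2$. Then $jr\leq CN^{7/6}$ and
\begin{equation}\label{Vpm}
N^2|g|^2\leq V_-\leq N^2|g|^2+CN^{7/6},\qquad\tfrac12b_1V_-\leq V_+\leq Cb_1N^{7/3}.
\end{equation}

\emph{Upper bound.} Let $\phi_-$ be the smooth function given by formula \eqref{phi} near $P_M$. It coincides with $\phi$ for $\zeta\leq0$. Hence $\phi\leq\phi_-+a\zeta_+$ near $P_M$ for some constant $a>0$, where $\zeta_+=\max(\zeta,0)$. For $\rho_1>0$ put
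\[
q=P_M-\rho_1\nu,\qquad\Psi_0=|g|(\rho_1-|\xi-q|),\qquad\Psi=\Psi_0-a\zeta_+ .
\]
At $P_M$ we have $\nabla\Psi_0=-g$ and $D^2\Psi_0=-|g|\rho_1^{-1}e\otimes e$. By (b), we can fix $\rho_1$ so small that $\Psi_0+\phi_-$ has a nondegenerate maximum at $P_M$. Thus, on a fixed square $S=\{|t|,|s|<\varrho\}$ with $\varrho<\rho_1/2$,
\begin{equation}\label{Psi}
\Psi\leq\phi(P_M)-\phi-c|\xi-P_M|^2 .
\end{equation}

We now fix $b_1=2(1+a/|g|)^2$. The function $\Psi$ is concave, and $N^2|\nabla\Psi|^2\leq V_\pm$ for $\pm\zeta>0$ by \eqref{Vpm}. So $e^{N\Psi}$ is a supersolution. Let $w$ be the solution in $S$ with boundary values $e^{N\Psi}$. By the maximum principle $0<w\leq e^{N\Psi}$, and \eqref{peak} follows from \eqref{Psi}.

\emph{Lower bound.} Let $\ell=N^{-1/3}$. By (c), for large $N$ the rectangle
\[
\{-\varrho<t<-\ell/2,\ |s|<N^{-1/2}\}
\]
lies in $\{\zeta<0\}$. On its side $t=-\varrho$ we have $w=e^{N\Psi_0}\geq c\,e^{N|g|\varrho}$. Put $\sigma=(V_-+\pi^2N/4)^{1/2}$, so that $\sigma\leq N|g|+CN^{1/6}$. The maximum principle gives, in the rectangle,
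\[
w\geq c\,e^{N|g|\varrho}\,\frac{\sinh(\sigma(-t-\ell/2))}{\sinh(\sigma(\varrho-\ell/2))}\,\cos\frac{\pi\sqrt N s}{2}.
\]
In particular $w\geq\exp(-CN^{1/6})$ at the point $t=-\ell$, $s=0$. Now apply \eqref{harnack} with $\mu=CN^{7/6}$ over a distance $C\ell$. This gives \eqref{lowcut}.
\end{proof}

The matrix $A_0$ is now fixed.

\section{Step 2: gluing local solutions}\label{step2}

For small $\delta>0$ let $\CC_\delta=B_\delta(0)\times\TT$. The next result uses only that $A_0$ is symmetric, uniformly elliptic and smooth on each $\overline{\Omega}_i$.

\begin{pr}\label{glue}
Given $\delta$, $K\geq1$ and an integer $l$, there is $C$ such that the following holds for all large $m$. Let $1\leq\lambda\leq m^K$, and let $W=W(x)$ satisfy
\begin{equation}\label{Wlip}
|W(x)-W(x')|\leq K+m^K|x-x'|\qquad\mbox{in }B_1(0).
\end{equation}
Suppose that for every $X=(x,z)\in\CC_\delta\setminus\Sigma$ there are a disc $B_{3\rho}(p)\subset B_1(0)$, with $\rho\geq m^{-K}$ and $x\in B_\rho(p)$, and a real solution of $Lw=0$ in $B_{3\rho}(p)\times\TT$ such that
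\begin{equation}\label{hyp}
\begin{gathered}
|w|\leq e^W,\qquad|\nabla w(X)|\geq K^{-1}e^{W(x)},\\
|w|\leq e^{W-m^{1/5}}\quad\mbox{outside }B_\rho(p)\times\TT .
\end{gathered}
\end{equation}
Then there are a symmetric matrix $H\in C_c^\infty(\CC_\delta\setminus\Sigma)$, with $\|H\|_{C^l}\leq1/m$, and a solution of
\begin{equation}\label{exact}
\dive((A_0+H)\nabla U)+\lambda U=0\qquad\mbox{in }\CC_\delta
\end{equation}
such that $\|e^{-W}U\|_{L^2}+\|e^{-W}\nabla U\|_{L^2}\leq m^C$ and $\|U\|_{L^2}\geq m^{-C}e^{W(0)}$.
\end{pr}

\begin{proof}
Mollifying $W$ at the scale $m^{-K}$ changes it by a bounded amount. So, at the cost of constant factors in \eqref{hyp}, we may assume that $|\nabla W|\leq Cm^K$. Write $\CC=\CC_\delta$ and put
\[
h=m^{-K-2},\qquad\eta=h^4,\qquad\CC'=\{X\in\CC:\dist(X,\Sigma\cup\partial\CC)>\eta\}.
\]
We call a function $f$ \emph{moderate} if, for every multi-index $\alpha$ and every $c>0$, there is $C$ such that $|\partial^\alpha f|\leq m^Ce^W$ at the points of $\CC$ whose distance from $\Sigma\cup\partial\CC$ exceeds $c\eta$. We call $f$ \emph{negligible} if $e^{m^{1/5}}f$ is moderate. All such bounds below are uniform with respect to the data.

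\emph{1. An approximate solution with a small critical set.}
For each $w$ as in \eqref{hyp}, take a cutoff $\chi(x)$ equal to $1$ on $B_{3\rho/2}(p)$, supported in $B_{2\rho}(p)$, with $|\partial^\alpha\chi|\leq C_\alpha\rho^{-|\alpha|}$. We have
\[
L(\chi w)=\dive(wA_0\nabla\chi)+A_0\nabla w\cdot\nabla\chi .
\]
By interior estimates, $\chi w$ is moderate and $L(\chi w)$ is negligible. By Caccioppoli's inequality on balls of radius $h$, the function $u=\chi w$ also satisfies
\begin{equation}\label{weak}
\|e^{-W}u\|_{H^1(\CC)}\leq m^C,\qquad|\langle Lu,e^{-W}\varphi\rangle|\leq m^Ce^{-m^{1/5}}\|\varphi\|_{H^1}\quad\forall\varphi\in H^1_0(\CC).
\end{equation}

Since the functions $\chi w$ are moderate, the lower bound in \eqref{hyp} at a point of $\CC'$ persists, up to a constant factor, in a ball of radius $m^{-C}$. We can therefore select $J\leq m^C$ of them, say $v_1,\dots,v_J$, such that
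\[
\max_i|\nabla v_i|\geq c\,e^W\qquad\mbox{in }\CC'.
\]
For $(t_1,\dots,t_J)\in[0,1]^J$ let $u=\sum t_iv_i$. Then $u$ is moderate, $Lu$ is negligible, and \eqref{weak} holds.

Fix $X\in\CC'$ and an index $i$ for which the maximum above is attained at $X$. Whatever the other coefficients, the values of $t_i$ for which $|\nabla u(X)|<\eta e^{W}$ form a set of measure at most $C\eta$. By Fubini's theorem we can choose the $t_i$ so that
\begin{equation}\label{good}
|\CC\setminus\mathcal G|\leq C\eta=Ch^4,\qquad\mbox{where }\ \mathcal G=\{X\in\CC':|\nabla u(X)|\geq\eta e^{W}\}.
\end{equation}
Since $u$ is moderate, there is $\eta'=m^{-C}<\eta/4$ such that $|\nabla u|\geq\eta e^W/2$ within distance $2\eta'$ of $\mathcal G$. Let $\Theta$ be a smooth function with $0\leq\Theta\leq1$, equal to $1$ on $\mathcal G$, supported within distance $\eta'$ of $\mathcal G$, and with $|\partial^\alpha\Theta|\leq C_\alpha(\eta')^{-|\alpha|}$.

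\emph{2. Moving the error away from the critical set.}
Tile $\RR^2\times\TT$ by cubes of side comparable to $h$. By \eqref{good}, the set $\CC\setminus\mathcal G$ occupies less than half of each cube. Poincar\'e's inequality on the cubes gives, for $\varphi\in H^1_0(\CC)$ extended by zero,
\begin{equation}\label{poinc}
h^{-2}\int\varphi^2\leq C\int\big(|\nabla\varphi|^2+h^{-2}\Theta\varphi^2\big).
\end{equation}
We have $\lambda+|\nabla W|^2\leq Cm^{2K}=o(h^{-2})$. By \eqref{poinc} and the Lax--Milgram theorem there is $v\in H^1_0(\CC)$ such that
\[
Lv-h^{-2}\Theta v=-Lu .
\]
Testing with $e^{-2W}v$ and writing $\varphi=e^{-W}v$, we find
\[
\int A_0\nabla\varphi\cdot\nabla\varphi+\big(h^{-2}\Theta-\lambda-A_0\nabla W\cdot\nabla W\big)\varphi^2=\langle Lu,e^{-W}\varphi\rangle .
\]
By \eqref{poinc} and \eqref{weak}, $\|e^{-W}v\|_{H^1}\leq m^Ce^{-m^{1/5}}$. Interior estimates now show that $v$ is negligible. Thus
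\[
L(u+v)=f,\qquad f=h^{-2}\Theta v,
\]
where $f$ is smooth, negligible and supported in $\supp\Theta$.

\emph{3. Absorbing the error in the coefficient.}
Set $U=u+v-f/\lambda$ and $F=A_0\nabla f/\lambda$. Then
\[
LU=-\dive F,
\]
and $F$ is negligible and supported in $\supp\Theta$. In a neighborhood of $\supp\Theta$ the vector $g=\nabla U$ is moderate and $|g|\geq\eta e^W/4$. There we define
\[
H=\frac{F\otimes g+g\otimes F}{|g|^2}-\frac{F\cdot g}{|g|^4}\,g\otimes g ,
\]
and we set $H=0$ elsewhere. This matrix is symmetric, belongs to $C^\infty_c(\CC\setminus\Sigma)$ and satisfies $H\nabla U=F$. This proves \eqref{exact}. The formula is unchanged if $F$ and $g$ are multiplied by the same constant. Therefore $\|H\|_{C^l}\leq m^Ce^{-m^{1/5}}\leq1/m$.

The upper bound for $U$ follows from \eqref{weak} and the estimates for $v$. By \eqref{good}, there is a point of $\mathcal G$ with $|x|<h$. At this point $|\nabla U|\geq c\eta e^{W(0)}$. Since $U$ is moderate, $\|U\|_{L^2}\geq m^{-C}e^{W(0)}$.
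\end{proof}

\section{Step 3: solutions concentrated at the edge}\label{step3}

\begin{pr}\label{onemode}
Let $\delta>0$ be small and let $l$ be an integer. For every large integer $m$ there are $\lambda\in[m^2,2m^2]$, a symmetric matrix $H\in C^\infty_c(\CC_\delta\setminus\Sigma)$ with $\|H\|_{C^l}\leq1/m$, and $u\in H^1_0(\Omega)$ supported in $\CC_\delta$, such that $\|u\|_{L^2}=1$ and
\[
\|\dive((A_0+H)\nabla u)+\lambda u\|_{H^{-1}(\Omega)}\leq e^{-2\lambda^\beta}.
\]
\end{pr}

\begin{proof}
\emph{1. The weight.} Let $\Lambda=m^{(17+\gamma)/20}=m^{2\beta+17/20}$ and
\[
\Phi=\mathcal F(\phi),\qquad\mathcal F(t)=m^{9/10}t^{1/\gamma}+\Lambda t .
\]
For $p\neq0$ put $N_p=\mathcal F'(\phi(p))\,r(p)^\gamma$. Both $N_p$ and $\Phi(p)$ are comparable to $m^{9/10}|p|+\Lambda|p|^\gamma$. Hence
\begin{equation}\label{Np}
N_p\geq cm^{7/10},\qquad m|p|\leq CN_p^{8/7}\qquad\mbox{if }|p|\geq\tfrac12m^{-1/5}.
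\end{equation}
The function $\mathcal F$ is concave, so \eqref{peak} with $N=N_p$ implies
\begin{equation}\label{peak2}
e^{-\Phi(p)}|w(x)|\leq\exp\Big(-\Phi(x)-cN_p\frac{|x-p|^2}{|p|^2}\Big).
\end{equation}

\emph{2. The trapped mode.} Let $\lambda$ be the first Dirichlet eigenvalue of $-\dive(G\nabla\,\cdot\,)+m^2b$ in $D$. Let $w_0>0$ be the eigenfunction, normalized by $\|w_0\|_{L^2(D)}=\exp(m^{17/20})$. We have $b\geq1+|x|^2$ in $D$, with equality in $\Gamma_2$. A test function supported in a disc contained in $\Gamma_2$, with radius and distance from the origin of order $m^{-1/2}$, gives
\[
m^2\leq\lambda\leq m^2+Cm .
\]

Test the equation of $w_0$ with $e^{2\psi}w_0$, where $\psi=cm|x|^2$ and $c$ is so small that $G\nabla\psi\cdot\nabla\psi\leq m^2|x|^2/2$. We obtain $\int(m|x|^2-C)e^{2\psi}w_0^2\leq0$, whence
\[
\int_De^{2\psi}w_0^2\leq C\int_{|x|\leq Cm^{-1/2}}w_0^2 .
\]
In particular $w_0\geq c\|w_0\|_{L^2}$ at some point with $|x|\leq Cm^{-1/2}$. By \eqref{harnack} with $\mu=Cm$ we get, in a fixed neighborhood of the origin,
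\[
-Cm^{1/2}-Cm|x|\leq\log w_0(x)-m^{17/20}\leq C\log m-cm|x|^2 .
\]
Put $\rho_0=m^{-1/20}$. In $B_{3\rho_0}(0)$ we have $0\leq\Phi\leq Cm^{17/20}$. Therefore
\begin{equation}\label{core}
\begin{aligned}
&w_0>1\geq e^{-\Phi}&&\mbox{for }|x|\leq m^{-1/5},\\
&w_0\leq e^{-\Phi-m^{1/5}}&&\mbox{for }\rho_0\leq|x|<3\rho_0 .
\end{aligned}
\end{equation}
From now on $w_0$ is restricted to $B_{3\rho_0}(0)$, and we set $j_0=m$.

\emph{3. The modes on the cut.} Let $p\in\Sigma_0$ with $\frac12m^{-1/5}\leq|p|\leq2\delta$. By \eqref{Np}, Lemma \ref{oncut} applies with $N=N_p$. It gives an integer $j_p$ and a positive function $w$ on $B_{3\rho_p}(p)$, where $\rho_p=c|p|$. Define
\[
w_p=\exp\big(-\Phi(p)+N_p^{9/10}\big)\,w .
\]
In the disc of radius $c|p|N_p^{-1/3}$ centered at $p$ we have $|\Phi-\Phi(p)|\leq CN_p^{2/3}$. By \eqref{lowcut} and \eqref{peak2},
\begin{equation}\label{seam}
\begin{aligned}
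&w_p>e^{-\Phi}&&\mbox{for }|x-p|<c|p|N_p^{-1/3},\\
&w_p\leq e^{-\Phi-m^{1/5}}&&\mbox{for }\rho_p\leq|x-p|<3\rho_p .
\end{aligned}
\end{equation}

\emph{4. Verification of the hypotheses of Proposition \ref{glue}.} Let
\[
W=\max\Big\{-\Phi,\ \sup_p\log w_p\Big\},
\]
where $p$ ranges over the origin and the points considered in part 3, and $\log w_p=-\infty$ outside $B_{3\rho_p}(p)$. The function $\log w_p$ can exceed $-\Phi$ only in $B_{\rho_p}(p)$. All the $j_p$, $N_p$ and $1/\rho_p$ are bounded by a fixed power of $m$. Hence \eqref{harnack} gives \eqref{Wlip}, with $K$ independent of $m$. Let $X=(x,z)\in\CC_\delta\setminus\Sigma$.

Suppose first that $W(x)>-\Phi(x)$. Choose $p$ with $\log w_p(x)\geq W(x)-1$. By \eqref{core} and \eqref{seam}, $x\in B_{\rho_p}(p)$. The function
\[
(x',z')\mapsto w_p(x')\sin\big(j_p(z'-z)\big)
\]
is annihilated by $L$, and its $z'$-derivative at $X$ is $j_pw_p(x)$. So it satisfies \eqref{hyp}.

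Suppose now that $W(x)=-\Phi(x)$. By \eqref{core} we have $|x|>m^{-1/5}$. By \eqref{seam}, applied at the point of the cut nearest to $x$, we have $\dist(x,\Sigma_0)\geq c|x|N_x^{-1/3}$. Apply Lemma \ref{offcut} with $p=x$ and $N=N_x$, and multiply the solution by $e^{-\Phi(x)}$. It is defined in $B_{3\rho}(x)$ with $\rho=c|x|N_x^{-1/3}$. By \eqref{peak2} it is bounded by $e^{-\Phi}\leq e^W$, and outside $B_\rho(x)$ it is bounded by $\exp(W-cN_x^{1/3})$. By \eqref{Np}, $cN_x^{1/3}\geq m^{1/5}$ for large $m$. Its gradient at $x$ is at least $e^{W(x)}$ in norm. So \eqref{hyp} holds in this case too.

\emph{5. Conclusion.} Let $H$ and $U$ be given by Proposition \ref{glue}. By \eqref{core}, $W(0)\geq0$, so $\|U\|_{L^2}\geq m^{-C}$. By \eqref{peak2} and the definition of $w_p$,
\[
W\leq-\Phi+C\Phi^{9/10}\leq-c\Lambda\qquad\mbox{for }\delta/2\leq|x|\leq\delta .
\]
Thus the $H^1$ norm of $U$ in this region is at most $e^{-c\Lambda}$, with a smaller $c$ depending on $\delta$. Take $\chi\in C^\infty_c(B_\delta(0))$ equal to $1$ on $B_{\delta/2}(0)$, and let $u=\chi U/\|\chi U\|_{L^2}$. By \eqref{exact}, the $H^{-1}$ norm in the statement is at most $m^Ce^{-c\Lambda}$. Since $\Lambda=m^{2\beta+17/20}$ and $\lambda\leq2m^2$, this is less than $e^{-2\lambda^\beta}$ for large $m$.
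\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix an integer $l$ and a small $\epsilon>0$. We apply Proposition \ref{onemode} repeatedly, obtaining $\delta_k$, $\lambda_k$, $H_k$ and $u_k$. At the $k$-th stage we first choose $\delta_k<1/k$ so small that $H_1,\dots,H_{k-1}$ vanish in $\CC_{\delta_k}$. We then choose $m$ so large that $\lambda_k\geq k$, $\|H_k\|_{C^{l+k}}\leq2^{-k}\epsilon$ and
\[
\|H_k\|_{L^\infty}\|\nabla u_i\|_{L^2}\leq2^{-k}e^{-2\lambda_i^\beta}\qquad\mbox{for all }i<k .
\]
The series $H=\sum H_k$ converges in $C^\infty(\overline\Omega)$. Its sum vanishes to infinite order on $\Sigma$ and has $C^l$ norm at most $\epsilon$. For $A=A_0+H$, the distribution $f_k=\dive(A\nabla u_k)+\lambda_ku_k$ satisfies
\[
\|f_k\|_{H^{-1}}\leq Ce^{-2\lambda_k^\beta}.
\]
The difference $y_k-e^{-\lambda_kt}u_k$ vanishes at $t=0$ and solves \eqref{heat} with source $e^{-\lambda_kt}f_k$. By the energy estimate its $L^2$ norm is at most $C\|f_k\|_{H^{-1}}$ for all $t\geq0$. Discarding finitely many $k$, we obtain \eqref{quasi}.
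\end{proof}

\section{Piecewise analytic coefficients}\label{secan}

We now prove Theorem \ref{analytic}. In this section $x$ denotes a point of $\overline\Omega$, and $\Sigma$ is the union of the closed $(n-1)$-simplices of the triangulation.

Let $f=\sum_{\lambda_i\leq\lambda}c_ie_i\neq0$, where the $e_i$ are orthonormal eigenfunctions with eigenvalues $\lambda_i$. Put
\[
U(x,s)=\sum_{\lambda_i\leq\lambda}c_i\,\frac{\sinh(\sqrt{\lambda_i}\,s)}{\sqrt{\lambda_i}}\,e_i(x),\qquad\mathsf A=\diag(A,1).
\]
Then $\dive(\mathsf A\nabla U)=0$ in $\Omega\times\RR$, and $U=0$, $\partial_sU=f$ for $s=0$. Let
\[
\epsilon=\|f\|_{L^2(\omega)},\qquad E=\|f\|_{L^2(\Omega)}+\sup_{\Omega\times(-3,3)}|U| .
\]
By local boundedness up to the boundary, $E\leq Ce^{4\sqrt\lambda}\|f\|_{L^2(\Omega)}$.

We use two known estimates for bounded solutions. For Lipschitz coefficients in a domain, the $L^2$ norm on an interior compact set is bounded in a H\"older way by the Cauchy data on a flat portion of the boundary, and also by the $L^2$ norm on an interior ball \cite[Theorems 1.7 and 5.1]{ARRV}. For coefficients that are Lipschitz on both sides of a hyperplane, the $L^2$ norm near a point of the hyperplane is bounded in a H\"older way by the $L^2$ norm on a nearby compact set lying on one given side \cite[Theorem 3.1]{FLVW}. Any two $n$-simplices are joined by a chain in which consecutive ones share an $(n-1)$-face. Hence, for every compact $\mathcal K\subset\Omega\setminus\Sigma$, there are $C$ and $\vartheta\in(0,1)$ such that
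\begin{equation}\label{base}
\sup_{x\in\mathcal K}|U(x,1)|\leq CE\,(\epsilon/E)^\vartheta .
\end{equation}
The next lemma allows us to approach $\Sigma$ with only a logarithmic loss in the exponent.

\begin{lemma}\label{ray}
Let $x_0\in\Sigma$ and let $\mathcal S$ be the open simplex containing it. For every small $R>0$ there is $C$ with the following property. Let $p\in\mathcal S\cap B_R(x_0)$ and $d\in(0,1)$. Let $\theta$ be a unit vector at $p$ pointing into an $n$-simplex and making an angle at least $d$ with its faces through $p$. Then $u(t)=U(p+Re^t\theta,1)$ satisfies
\[
|u(-\tau)|\leq e^{C\tau}\,Cd^{-C}E\,\Big(E^{-1}\sup_{[-3,-2]}|u|\Big)^{\tau^{-C}}\qquad\mbox{for }\tau\geq3 .
\]
\end{lemma}

\begin{proof}
Take $R$ so small that every closed simplex meeting $B_{3R}(x_0)$ contains $\mathcal S$. Translate and dilate the ball of radius $R$ centered at $(p,1)$ to the unit ball of $\RR^{n+1}$. There the domain and the partition are conical. On each cone, $\mathsf A$ extends holomorphically to the complex ball of radius $2$, where it differs by $O(R)$ from a constant positive definite matrix.

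Let $S$ be the section of the domain by the unit sphere, and let $a=(n-1)/2>0$. On $(-\infty,0)\times S$ put $V(t,\theta')=e^{at}U(e^t\theta')$. By Caccioppoli's inequality, $\|V\|_{H^1}\leq CE$. For real $\sigma$ near $1$, the function $V_\sigma(t,\theta')=V(\sigma t,\theta')$ has the same boundary values as $V$ and satisfies
\[
\int\mathsf A(e^{\sigma t}\theta')\,\mathcal D_\sigma V_\sigma\cdot\mathcal D_\sigma\overline\varphi\,dt\,d\theta'=0\qquad\forall\varphi\in H^1_0\big((-\infty,0)\times S\big),
\]
where $\mathcal D_\sigma=\theta'(\sigma^{-1}\partial_t-a)+\nabla_{\theta'}$. For such $\varphi$,
\[
\int|\mathcal D_1\varphi|^2=\int|\partial_t\varphi|^2+a^2|\varphi|^2+|\nabla_{\theta'}\varphi|^2 .
\]
Hence, if $R$ and $c$ are small, the forms above are uniformly coercive and holomorphic in $\sigma$ for complex $\sigma$ with $|\sigma-1|<c$. By the Lax--Milgram theorem, $V_\sigma$ extends to a holomorphic family of solutions with $\|V_\sigma\|_{H^1}\leq CE$. Interior estimates give $|V_\sigma(t,(\theta,0))|\leq Cd^{-C}E$ for $t\leq-1$.

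It follows that $e^{at}u(t)$ extends holomorphically, with this bound, to the union of the discs of center $t\leq-1$ and radius $c|t|$. The extensions agree on the intersections, because they agree on the real axis. In this domain the point $-\tau$ is joined to $[-3,-2]$ by a Harnack chain of $C\log\tau$ discs. So the harmonic measure of $[-3,-2]$ at $-\tau$ is at least $\tau^{-C}$. The two-constants theorem gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{analytic}]
We claim that every $x_0\in\overline\Omega$ has a neighborhood and a constant $C$ such that, for $x\in\Omega$ in this neighborhood and $0<d\leq1/3$,
\begin{equation}\label{claim}
|U(x,1)|\leq d^{-C}E\,(\epsilon/E)^{|\log d|^{-C}}\qquad\mbox{whenever }\dist(x,\Sigma)\geq d .
\end{equation}
We use descending induction on the dimension of the open simplex $\mathcal S$ containing $x_0$. If this dimension is $n$, the claim follows from \eqref{base}.

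Otherwise let $R$ be as in Lemma \ref{ray}. Let $x$ be close to $x_0$, let $p$ be its orthogonal projection on $\mathcal S$, and write $x=p+Re^{-\tau}\theta$ with $|\theta|=1$. Then $3\leq\tau\leq|\log d|$, and $\theta$ makes an angle at least $d$ with the faces through $p$. The points $p+Re^t\theta$ with $-3\leq t\leq-2$ are dilates of $x$ about $p$ by a factor at least $1$. Hence they are at distance at least $d$ from $\Sigma$. They also lie in a fixed compact set, all of whose points belong to open simplices of dimension larger than that of $\mathcal S$. By the induction hypothesis and compactness, \eqref{claim} holds at these points. Lemma \ref{ray} then gives \eqref{claim} at $x$, with a larger $C$. This proves the claim, and by compactness \eqref{claim} holds in all of $\Omega$ with one constant.

The function $g=U(\cdot,1)$ satisfies $\|g\|_{L^2}\geq\|f\|_{L^2}$ and $\|g\|_{H^1}\leq C\sqrt\lambda\,\|g\|_{L^2}$. By the trace inequality on hyperplanes parallel to the faces,
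\[
\int_{\dist(x,\Sigma)<d}g^2\leq Cd\,\|g\|_{L^2}\|g\|_{H^1}\leq\tfrac12\|g\|_{L^2}^2\qquad\mbox{for }d=c/\sqrt\lambda .
\]
Thus \eqref{claim} gives
\[
\|f\|_{L^2}\leq\lambda^CE\,(\epsilon/E)^{\vartheta},\qquad\vartheta=(\log\lambda)^{-C}.
\]
Since $E\leq Ce^{4\sqrt\lambda}\|f\|_{L^2}$, we obtain $(E/\epsilon)^\vartheta\leq e^{C\sqrt\lambda}$. As $\|f\|_{L^2}\leq E$, this proves \eqref{spectral}.

In particular, \eqref{spectral} holds with the constant $\exp(C\lambda^{2/3})$. A spectral inequality with constant $\exp(C\lambda^\alpha)$, $\alpha<1$, implies \eqref{obs} for every $T>0$; see \cite{LR} and \cite[Theorem 2.2]{LM}.
\end{proof}

\section{Appendix}

The following inequality was used in Lemma \ref{offcut}. Since it is exact, no relation between $\lambda$ and $N$ is needed there.

\begin{lemma}\label{bessel}
For all $s_0>0$ and $Y>0$ there is $\alpha>0$ such that $J_\alpha(s_0)>0$ and
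\[
|J_\alpha(s)|\leq J_\alpha(s_0)\,(s/s_0)^Y\qquad\mbox{for all }s>0 .
\]
\end{lemma}

\begin{proof}
We use classical facts from \cite[Chapter XV]{Wa}. For $\alpha\geq0$ the positive zeros $j_{\alpha,i}$ of $J_\alpha$ are continuous increasing functions of $\alpha$, and $j_{\alpha,1}>\alpha$. The successive local maxima of $|J_\alpha|$ decrease. Finally,
\[
J_\alpha(s)=\frac{(s/2)^\alpha}{\Gamma(\alpha+1)}\prod_{i\geq1}\Big(1-\frac{s^2}{j_{\alpha,i}^2}\Big).
\]
By the product formula, $\log J_\alpha$ is a concave function of $\log s$ on $(0,j_{\alpha,1})$. Its slope at $s_0$ is
\[
\alpha-2\sum_{i\geq1}\frac{s_0^2}{j_{\alpha,i}^2-s_0^2}.
\]
This is continuous on the interval $\{\alpha\geq0:j_{\alpha,1}>s_0\}$. It is negative near the left end of this interval and tends to $+\infty$ as $\alpha\to\infty$. Choose $\alpha$ for which it equals $Y$. Concavity gives the inequality on $(0,j_{\alpha,1})$. For $s\geq j_{\alpha,1}$ we have $|J_\alpha(s)|\leq\max_{(0,j_{\alpha,1})}J_\alpha$, and the right-hand side of the inequality is increasing in $s$. So the inequality holds there too.
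\end{proof}

\end{document}
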